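\documentclass[12pt]{article}
\usepackage{amssymb,latexsym}

\newcommand{\cf}{\mathop{\rm cf}\nolimits}
\newcommand{\cp}{\mathop{\rm cp}\nolimits}
\newcommand{\dom}{\mathop{\rm dom}\nolimits}
\newcommand{\Refl}{{\rm Refl}}
\newcommand{\ITP}{{\rm ITP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{MQ}[theorem]{Main Question}
\newtheorem{MT}[theorem]{Main Theorem}
\newtheorem{MC}[theorem]{Main Corollary}
\newtheorem{GMT}[theorem]{Generalized Main Theorem}
\newtheorem{GMC}[theorem]{Generalized Main Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\square$\par\bigskip}

\title{Strong Compactness Gives Supercompactness\\ up to a Bounded Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove in ZFC that every strongly compact cardinal $\kappa$, except possibly the least, is supercompact up to a bounded error. There is a single cardinal $\nu$ such that for every $\lambda$, some fine measure on $P_\kappa(\lambda)$ confines each choice function to at most $\nu$ values. As an application, a proper class of strongly compact cardinals implies that a proper class of cardinals have the super tree property ITP, the principle which characterizes supercompactness among inaccessible cardinals. In particular, ITP is consistent relative to strongly compact cardinals alone.
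\end{abstract}

\section{Introducing the Main Question}\label{s1}

Every measure on a measurable cardinal $\kappa$ projects to a normal one. As Apter and Hamkins recount in \cite{AH}, Solovay expected normality to come just as cheaply on $P_\kappa(\lambda)$, which would make every strongly compact cardinal supercompact. This is false, and it remains open whether the two notions are equiconsistent. The work that bears on how much of Solovay's expectation survives falls into four groups.

\begin{enumerate}
\item {\it Weak normality.} The ideas of Solovay \cite{So} and Ketonen \cite{Ke} show that if $\kappa$ is strongly compact and $\lambda\ge\kappa$ is regular, then there is a fine measure on $P_\kappa(\lambda)$ for which every choice function is bounded below $\lambda$ almost everywhere. So a choice function can be confined to fewer than $\lambda$ values, but the error grows with $\lambda$.

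\item {\it Counterexamples.} Menas \cite{Me} showed that the least measurable limit of strongly compact cardinals is strongly compact and not supercompact. Magidor \cite{Ma76} forced the least strongly compact cardinal to be the least measurable, and later did the same for the first $n$ such cardinals (see \cite{AC}). Apter and Hamkins \cite{AH} classified the known constructions and applied them to many cardinals at once. Their results give models with a proper class of strongly compact cardinals and no supercompact cardinal.

\item {\it The structure of ultrapowers.} Goldberg \cite{G1} proved from the Ultrapower Axiom that every strongly compact cardinal is supercompact or a measurable limit of supercompact cardinals. In \cite{G2} he showed that several other consequences of that axiom have ZFC analogues above a strongly compact cardinal. Recently, You \cite{Y} has used minimal covers in strongly compact ultrapowers to study the GCH.

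\item {\it Tree properties.} An inaccessible cardinal is strongly compact iff it has the strong tree property, and it is supercompact iff it has the super tree property ITP (see \cite{Ma74} and \cite{W}). Both properties can hold at successor cardinals. Extending a theorem of Magidor and Shelah \cite{MS}, Fontanella \cite{Fo} obtained the strong tree property at the successor of a singular limit of strongly compact cardinals. Hachtman and Sinapova \cite{HS} obtained ITP at the successor of a limit of $\omega$ supercompact cardinals. Every earlier consistency proof for ITP that we know of, at any cardinal, starts from a supercompact cardinal.
\end{enumerate}

To measure the failure of normality, call a fine ultrafilter $U$ on $P_\kappa(\lambda)$ {\it $\nu$-normal} if whenever $f(x)\in x$ for $U$-almost all $x$, there is a set $Y$ with $|Y|\le\nu$ such that $f(x)\in Y$ for $U$-almost all $x$. Say that $\kappa$ is {\it supercompact modulo $\nu$} if for every $\lambda\ge\kappa$ there is a $\kappa$-complete $\nu$-normal fine ultrafilter on $P_\kappa(\lambda)$. For $0<\nu<\kappa$ this is just supercompactness. In general, it says that the error does not depend on $\lambda$.

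\begin{MQ}
Must a strongly compact cardinal be supercompact modulo some $\nu$? Does strong compactness imply the combinatorial principles that characterize supercompactness?
\end{MQ}

We answer the first part affirmatively for every strongly compact cardinal but the least. No forcing, cardinal arithmetic or inner model hypothesis is involved.

\begin{MT}\label{main}
Suppose that $\kappa$ is strongly compact and is not the least strongly compact cardinal. Then there is a cardinal $\nu\ge\kappa$, smaller than every $\Sigma_2$-correct cardinal above $\kappa$, such that $\kappa$ is supercompact modulo $\nu$. Moreover, for every ordinal $\lambda$ of cofinality greater than $\nu$, there are elementary embeddings $i:V\to N$ and $k:N\to M$ such that:
\begin{enumerate}
\item $j=k\circ i$ has critical point $\kappa$;
\item every element of $N$ is of the form $i(f)(b)$, where $f:\nu\to V$ and $b<i(\nu)$;
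\item $k''i(V_\lambda)$ belongs to $M$ and has size less than $j(\kappa)$ there.
\end{enumerate}
\end{MT}

Thus $j$ is an extender ultrapower by functions with the fixed domain $\nu$, followed by an embedding which has the defining property of a supercompactness embedding. This is the shape of the embeddings in Menas's example, and the theorem is a ZFC analogue of Goldberg's result in (3). Note also that a $\nu$-normal measure on $P_\kappa(\lambda)$ is weakly normal at all regular cardinals in $(\nu,\lambda]$ at once.

For objects of size at least $\nu$, an error of size $\nu$ does no harm. This gives an affirmative answer to the second part of the Main Question.

\begin{MC}\label{cor}
If $\mu$ is a singular $\Sigma_2$-correct limit of strongly compact cardinals, then $\ITP(\mu^+)$ holds. Hence if there is a proper class of strongly compact cardinals, then $\ITP$ holds at a proper class of cardinals. Also, if there are $\omega^2$ strongly compact cardinals, then some $V_\Omega$ satisfies ZFC together with ``$\ITP$ holds at some cardinal''.
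\end{MC}

A limit of supercompact cardinals is $\Sigma_2$-correct, so this includes the theorem of Hachtman and Sinapova. It also applies in the models of \cite{AH} that have no supercompact cardinals.

The smaller strongly compact cardinal is used only for stationary reflection. Let $\Refl(\theta)$ say that for any stationary sets $T_n\subseteq\theta$, $n<\omega$, consisting of ordinals of cofinality $\omega$, there is a $\gamma<\theta$ of uncountable cofinality such that every $T_n\cap\gamma$ is stationary in $\gamma$. Following \cite{BM}, for uncountable $\eta\le\kappa$ we say that $\kappa$ is {\it $\eta$-strongly compact} if for every $\lambda\ge\kappa$ there is an $\eta$-complete fine ultrafilter on $P_\kappa(\lambda)$.

\begin{GMT}\label{gen}
Suppose that $\delta<\eta\le\kappa$, that $\kappa$ is $\eta$-strongly compact, and that $\Refl(\theta)$ holds for every regular $\theta\in[\delta,\kappa)$. Then there is a cardinal $\nu\ge\kappa$, smaller than every $\Sigma_2$-correct cardinal above $\kappa$, such that for every $\lambda\ge\kappa$ there is an $\eta$-complete $\nu$-normal fine ultrafilter on $P_\kappa(\lambda)$.
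\end{GMT}

Martin's Maximum implies $\Refl(\theta)$ for all regular $\theta\ge\omega_2$ \cite{FMS}. Under that axiom, therefore, the least strongly compact cardinal is no exception.

\begin{GMC}\label{gencor}
Suppose that $\mu$ is singular and $\Sigma_2$-correct, and that for every uncountable $\eta<\mu$ there is an $\eta$-strongly compact cardinal below $\mu$. Then for every regular $\Theta>\mu^+$, the $\mu^+$-guessing models are stationary in $P_{\mu^+}(H_\Theta)$, and $\ITP(\mu^+)$ holds.
\end{GMC}

In particular, a proper class of almost strongly compact cardinals already yields a proper class of cardinals with ITP. By \cite{BU}, that hypothesis is equivalent to the tameness of all abstract elementary classes.

These results do not settle the equiconsistency problem. The embedding $k$ of the Main Theorem is definable over $V$, but we do not claim that it is definable over $N$, and we do not obtain a model with a supercompact cardinal.

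We end this section with definitions and conventions. Our background reference is \cite{K}. A cardinal $\chi$ is $\Sigma_2$-correct if $V_\chi\prec_{\Sigma_2}V$. Such cardinals form a closed unbounded class of strong limit cardinals. All embeddings have transitive targets. The ultrapower of $V$ by a countably complete ultrafilter is closed under $\omega$-sequences, and the ultrapower map is continuous at ordinals of cofinality $\omega$.

Given $j:V\to M$ and a set $X$, a {\it cover} of $X$ is a set $A\in M$ with $j''X\subseteq A\subseteq j(X)$. It has {\it width at most $\nu$} if every $a\in A$ lies in $j(Y)$ for some $Y\subseteq X$ with $|Y|\le\nu$. Width is a different matter from size: $j''X$ has width $1$, however large $X$ is.

Covers and fine ultrafilters correspond in the usual way. Suppose that $A$ is a cover of $X$ of width at most $\nu$, that $|A|^M<j(\kappa)$, and that $\cp(j)\ge\eta$. Then $\{S\subseteq P_\kappa(X):A\in j(S)\}$ is an $\eta$-complete fine ultrafilter. It is $\nu$-normal because $j(f)(A)\in A$ for each choice function $f$. Conversely, if $U$ is such an ultrafilter, then $[{\rm id}]_U$ is such a cover for the ultrapower map, since its elements are represented by choice functions. Covers transfer along bijections, and if $X_0\subseteq X$, then $A\cap j(X_0)$ is a cover of $X_0$ of width at most $\nu$.

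Let $\theta$ be regular and uncountable, and let $\lambda\ge\theta$. A {\it list} is a sequence $\la d_z:z\in P_\theta(\lambda)\ra$ with $d_z\subseteq z$. It is {\it thin} if $|\{d_y\cap z:y\supseteq z\}|<\theta$ for a club of $z$. An {\it ineffable branch} is a set $b\subseteq\lambda$ such that $d_z=b\cap z$ for stationarily many $z$. The principle $\ITP(\theta)$ says that for every $\lambda\ge\theta$, every thin list has an ineffable branch.

A model $R\prec H_\Theta$ is {\it $\theta$-guessing} (compare \cite{VW}) if whenever $\alpha\in R$ is an ordinal, $e\subseteq\alpha$, and $e\cap z\in R$ for all $z\in R\cap P_\theta(\alpha)$, there is a $b\in R$ with $b\cap R=e\cap R$. We will use the fact that a club in $P_\theta(X)$ is closed under unions of directed subfamilies of size less than $\theta$ \cite[Section 25]{K}.

\section{Two Useful Propositions}\label{s2}

The first proposition produces covers of small width, and the second puts them to use.

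\begin{prop}\label{p1}
Let $j:V\to M$ be the ultrapower by a countably complete ultrafilter, and let $\mu$ be a singular cardinal of cofinality $\omega$. Put $\sigma=\sup j''\mu^+$ and $\theta=\cf^M(\sigma)$. Suppose that $\sigma<j(\mu^+)$ and that $M\models\Refl(\theta)$. Then for some $\nu<\mu$, there is a cover $A$ of $\mu$ of width at most $\nu$ with $|A|^M\le\theta$.
\end{prop}

\begin{prop}\label{p2}
Let $\mu$ be a singular cardinal such that:
\begin{itemize}
\item[(a)] for every uncountable $\eta<\mu$, there is an $\eta$-strongly compact cardinal below $\mu$;
\item[(b)] for every set $X$, there are an embedding $j:V\to M$ with $\cp(j)>\cf(\mu)$ and a cover $A$ of $X$ of width at most $\mu$ with $|A|^M\le j(\mu)$.
\end{itemize}
Then for every regular $\Theta>\mu^+$, the $\mu^+$-guessing models are stationary in $P_{\mu^+}(H_\Theta)$, and $\ITP(\mu^+)$ holds.
\end{prop}

The cover in Proposition \ref{p1} is a familiar one. It comes from Solovay's lemma on stationary partitions \cite{So} and appears in the treatment of Ketonen's covering theorem in \cite{G1}. The new point is that reflection {\it inside $M$} bounds its width. The use of reflection to trap countable sets in small ones goes back to work on the Singular Cardinals Hypothesis by Shelah \cite{Sh} and Viale \cite{V}. The proof of Proposition \ref{p2} adapts the arguments of \cite{MS}, \cite{Fo} and \cite{HS}, with a cover of small width in place of $j''X$.

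We begin with a standard lemma.

\begin{lemma}\label{stat}
Let $j:V\to M$ be the ultrapower by a countably complete ultrafilter, let $\rho$ be regular and uncountable, and let $S\subseteq\rho$ be a stationary set of ordinals of cofinality $\omega$. Then $j''S$ is stationary in $\sup j''\rho$.
\end{lemma}

\begin{proof}
Let $C$ be club in $\sup j''\rho$. For $\alpha<\rho$, choose $h(\alpha)<\rho$ so that $C$ meets the interval $(j(\alpha),j(h(\alpha)))$. Take $\beta\in S$ closed under $h$. Then $j(\beta)=\sup j''\beta$ is a limit point of $C$, so $j(\beta)\in C$.
\end{proof}

We now prove Proposition \ref{p1}.

\medskip
\begin{proof}
Partition the ordinals of cofinality $\omega$ below $\mu^+$ into stationary sets $\la S_\xi:\xi<\mu\ra$. For $\gamma<\mu^+$ of uncountable cofinality, let
\[A_\gamma=\{\xi<\mu:S_\xi\cap\gamma\mbox{ is stationary in }\gamma\},\]
and for other $\gamma$ let $A_\gamma=\emptyset$. The sets $S_\xi$ with $\xi\in A_\gamma$ are disjoint, and all of them meet any given club in $\gamma$ of order type $\cf(\gamma)$. Since $\mu$ is singular, it follows that
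\[|A_\gamma|\le\cf(\gamma)<\mu.\]

Let $\la S^*_\xi:\xi<j(\mu)\ra$ and $\la A^*_\gamma:\gamma<j(\mu^+)\ra$ be the images of these two sequences under $j$, and set $A=A^*_\sigma$. We have $\theta\ge\cf^V(\sigma)=\mu^+>\omega$, and $|A|^M\le\theta$ by elementarity. For $\xi<\mu$, the set $S^*_{j(\xi)}\cap\sigma$ contains $j''S_\xi$. By Lemma \ref{stat} it is stationary in $\sigma$, in $V$ and hence in $M$. So $j(\xi)\in A$, and $A$ is a cover of $\mu$.

Two lemmas will bound the width of $A$.

\begin{lemma}\label{trap}
Every countable subset of $A$ is contained in $A^*_\gamma$ for some $\gamma<\sigma$.
\end{lemma}

\begin{proof}
Let $a_n\in A$ for $n<\omega$. The sequence $\la a_n:n<\omega\ra$ is in $M$, and we work there. Let $g:\theta\to\sigma$ be increasing, continuous and cofinal, and let $T_n$ be the set of limit ordinals $\zeta<\theta$ with $g(\zeta)\in S^*_{a_n}$. Since $a_n\in A^*_\sigma$, each $T_n$ is a stationary set of ordinals of cofinality $\omega$. By $\Refl(\theta)$, there is a $\zeta<\theta$ of uncountable cofinality in which every $T_n\cap\zeta$ is stationary. Then $\gamma=g(\zeta)$ has uncountable cofinality, and every $S^*_{a_n}\cap\gamma$ is stationary in $\gamma$. Thus $a_n\in A^*_\gamma$ for all $n$.
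\end{proof}

Fix an increasing sequence $\la\mu_n:n<\omega\ra$ of infinite cardinals cofinal in $\mu$.

\begin{lemma}\label{small}
For every $\gamma<\sigma$, there are $n<\omega$ and $Y\subseteq\mu$ such that $|Y|\le\mu_n$ and $A^*_\gamma\subseteq j(Y)$.
\end{lemma}

\begin{proof}
Because $\gamma<\sigma$, there is a $\beta<\mu^+$ with $\gamma<j(\beta)$. In $V$, write $\beta$ as an increasing union of sets $B_n$ with $|B_n|\le\mu_n$, and let
\[Y_n=\bigcup\{A_\alpha:\alpha\in B_n\mbox{ and }|A_\alpha|\le\mu_n\}.\]
Then $|Y_n|\le\mu_n$, and for every $\alpha<\beta$ there is an $n$ with $A_\alpha\subseteq Y_n$. Since $j(\la Y_n:n<\omega\ra)=\la j(Y_n):n<\omega\ra$, elementarity gives an $n$ with $A^*_\gamma\subseteq j(Y_n)$.
\end{proof}

Suppose now that there is no $n$ for which $A$ has width at most $\mu_n$. For each $n$, choose $a_n\in A$ lying in no set $j(Y)$ with $Y\subseteq\mu$ and $|Y|\le\mu_n$. By Lemma \ref{trap}, all the $a_n$ lie in a single $A^*_\gamma$ with $\gamma<\sigma$. Take $n$ and $Y$ for this $\gamma$ as in Lemma \ref{small}. Then $a_n\in j(Y)$ and $|Y|\le\mu_n$, contrary to the choice of $a_n$. This proves Proposition \ref{p1}.
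\end{proof}

Next we prove Proposition \ref{p2}.

\medskip
\begin{proof}
Let $\theta=\mu^+$. If $\kappa$ is $\eta$-strongly compact, then the ultrapower by an $\eta$-complete fine ultrafilter on $P_\kappa(\kappa^+)$ has critical point in $[\eta,\kappa]$. So by (a), $\mu$ is a limit of measurable cardinals, and in particular a strong limit cardinal.

Fix a regular $\Theta>\theta$, and let $Q=P_\theta(H_\Theta)$. Take $j:V\to M$ and a cover $A$ of $Q$ as in (b), and let $R^*=\bigcup A$. Then $R^*\in M$.

\begin{lemma}\label{union}
$R^*=\bigcup\{j(w):w\in Q\}$, and $R^*\in j(D)$ for every club $D\subseteq Q$.
\end{lemma}

\begin{proof}
Each $j(w)$ with $w\in Q$ belongs to $A$. Conversely, each $a\in A$ lies in $j(Y)$ for some $Y\subseteq Q$ with $|Y|\le\mu$. Then $w=\bigcup Y$ is in $Q$, and $a\subseteq j(w)$. This proves the first assertion.

It also shows that any two elements of $A$ are contained in some $j(w)$ with $w\in D$. Hence $A\cap j(D)$, which is in $M$, is a directed subfamily of $j(D)$ with union $R^*$. Its size in $M$ is less than $j(\theta)$, so $R^*\in j(D)$.
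\end{proof}

In particular $R^*\prec j(H_\Theta)$, and $j(x)\in R^*$ for every $x\in H_\Theta$.

\begin{lemma}\label{guess}
$M\models$ ``$R^*$ is $j(\theta)$-guessing''.
\end{lemma}

\begin{proof}
Let $\alpha\in R^*$ be an ordinal, and let $e\in M$ be a subset of $\alpha$ such that $e\cap z\in R^*$ for all $z\in R^*\cap P_{j(\theta)}(\alpha)^M$. By Lemma \ref{union} and the regularity of $\Theta$, there is a $\lambda\in[\theta,\Theta)$ with $\alpha<j(\lambda)$. Let $P=P_\theta(\lambda)$.

For $z\in P$, the set $j(z)\cap\alpha$ is in $R^*$, and therefore so is $e\cap j(z)$. By Lemma \ref{union}, there is a family $L_z$ of at most $\mu$ subsets of $z$ with $e\cap j(z)\in j(L_z)$. Fix infinite cardinals $\la\mu_\xi:\xi<\cf(\mu)\ra$ cofinal in $\mu$, and write $L_z$ as the union of $\cf(\mu)$ pieces, the $\xi$th of size at most $\mu_\xi$. Since $\cp(j)>\cf(\mu)$, the set $j(L_z)$ is the union of the images of the pieces. So there are $\xi(z)<\cf(\mu)$ and $K_z\subseteq L_z$ with
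\[|K_z|\le\mu_{\xi(z)}\quad\mbox{and}\quad e\cap j(z)\in j(K_z).\]
Any $\mu$ elements of $P$ have an upper bound in $P$, so $\xi(z)$ takes a constant value $\xi$ on some cofinal $I\subseteq P$. Put $\tau=\mu_\xi$. For $z\in I$, enumerate $K_z$, possibly with repetitions, as $\{s^z_\iota:\iota<\tau\}$.

Since $(2^\tau)^+<\mu$, (a) gives a $\kappa'<\mu$ and a $(2^\tau)^+$-complete fine ultrafilter on $P_{\kappa'}(P)$. Push it forward along a map sending each $x\in P_{\kappa'}(P)$ to an element of $I$ containing $\bigcup x$. The result is a $(2^\tau)^+$-complete ultrafilter $\cal U$ on $I$ which contains $\{y\in I:z\subseteq y\}$ for every $z\in P$. For $\iota<\tau$, define
\[b_\iota=\{\beta<\lambda:\beta\in s^y_\iota\mbox{ for ${\cal U}$-almost all }y\},\]
and let ${\cal B}=\{b_\iota:\iota<\tau\}$.

We claim that for each $z\in I$ there is a $b\in j({\cal B})$ with
\[e\cap j(z)=b\cap j(z).\]
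For $y\in I$ with $z\subseteq y$, let $f_y$ be the partial function from $\tau$ to $K_z$ which sends $\iota$ to $s^y_\iota\cap z$ whenever this set is in $K_z$. There are at most $2^\tau$ partial functions from $\tau$ to $K_z$, so there is one, $f$, with $f_y=f$ for $\cal U$-almost all $y$. By the definition of $b_\iota$, we have $f(\iota)=b_\iota\cap z$ for all $\iota\in\dom(f)$. Fix $y\in I$ with $z\subseteq y$ and $f_y=f$. Then in $V$,
\[\forall s\in K_y\ \bigl(s\cap z\in K_z\ \rightarrow\ \exists b\in{\cal B}\ \ s\cap z=b\cap z\bigr).\]
Apply $j$ to this statement, and take $s=e\cap j(y)$. This set is in $j(K_y)$, and $s\cap j(z)=e\cap j(z)$ is in $j(K_z)$. The claim follows.

Since $|{\cal B}|\le\tau$, there is a $z_0\in I$ on which distinct members of $\cal B$ have distinct traces. By elementarity and the claim, there is exactly one $b^*\in j({\cal B})$ with $b^*\cap j(z_0)=e\cap j(z_0)$. So $b^*$ witnesses the claim for every $z\in I$ containing $z_0$. By Lemma \ref{union}, the sets $j(z)$ for these $z$ have union $R^*\cap j(\lambda)$. Therefore $b^*\cap R^*=e\cap R^*$. Finally, ${\cal B}\in Q$, so $b^*\in j({\cal B})\subseteq R^*$.
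\end{proof}

By Lemmas \ref{union} and \ref{guess} and elementarity, every club in $Q$ contains a $\theta$-guessing model.

To deduce $\ITP(\theta)$ we argue as in \cite{VW}. Let $d$ be a list on $P_\theta(\lambda)$ whose thinness is witnessed by the club $C$, and choose a regular $\Theta>\theta$ with $d,C\in H_\Theta$. Let $R\in P_\theta(H_\Theta)$ be any $\theta$-guessing model with $\mu\cup\{\mu,\lambda,d,C\}\subseteq R$. Every element of $R$ of size at most $\mu$ is then a subset of $R$. Put $e=d_{R\cap\lambda}$.

Given $z\in R\cap P_\theta(\lambda)$, choose $z'\in R\cap C$ containing $z$. The set $\{d_y\cap z':y\supseteq z'\}$ is in $R$ and has size at most $\mu$, so it is a subset of $R$. It contains $e\cap z'$, because $z'\subseteq R\cap\lambda$. Hence $e\cap z\in R$.

Since $R$ is $\theta$-guessing, there is a $b_R\in R$ with $b_R\cap R=e$, and we may take $b_R\subseteq\lambda$. By Fodor's lemma, $b_R$ has a constant value $b$ for stationarily many $R$. The corresponding sets $R\cap\lambda$ form a stationary subset of $P_\theta(\lambda)$, so $b$ is an ineffable branch. This proves Proposition \ref{p2}.
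\end{proof}

\section{The Proof of the Main Theorem}\label{s3}

We start with the Generalized Main Theorem \ref{gen}.

\medskip
\begin{proof}
Let $\delta<\eta\le\kappa$ be as in the statement. We first prove a local version, which applies to every fine ultrafilter.

\begin{lemma}\label{local}
Let $\mu>\kappa$ be a cardinal of cofinality $\omega$. Every $\eta$-complete fine ultrafilter on $P_\kappa(\mu^+)$ projects, for some $\nu<\mu$, to an $\eta$-complete $\nu$-normal fine ultrafilter on $P_\kappa(\mu)$.
\end{lemma}

\begin{proof}
Let $j:V\to M$ be the ultrapower map, let $\sigma=\sup j''\mu^+$, and let $\theta=\cf^M(\sigma)$. The set $[{\rm id}]\cap\sigma$ is in $M$, is cofinal in $\sigma$, and has size less than $j(\kappa)$ in $M$. So $\theta<j(\kappa)$. As $j(\mu^+)$ is regular in $M$ and larger than $j(\kappa)$, this gives $\sigma<j(\mu^+)$.

On the other hand, $\theta\ge\mu^+>\delta$, and $j(\delta)=\delta$ because $\cp(j)\ge\eta>\delta$. Thus $\theta$ is a regular cardinal of $M$ in $[j(\delta),j(\kappa))$, and $M\models\Refl(\theta)$ by elementarity. Proposition \ref{p1} gives a $\nu<\mu$ and a cover of $\mu$ of width at most $\nu$ whose size in $M$ is less than $j(\kappa)$. The ultrafilter derived from this cover is as required.
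\end{proof}

Let $\chi$ be the least $\Sigma_2$-correct cardinal above $\kappa$, and suppose that no cardinal $\nu\in[\kappa,\chi)$ satisfies the conclusion of the theorem. For each such $\nu$, let $\lambda(\nu)\ge\kappa$ be the least cardinal for which $P_\kappa(\lambda(\nu))$ carries no $\eta$-complete $\nu$-normal fine ultrafilter. Whether $\lambda$ has this property is decided in $V_{\lambda+\omega}$, so the existence of such a $\lambda$ is a $\Sigma_2$ assertion about $\kappa$, $\eta$ and $\nu$. Hence $\lambda(\nu)<\chi$.

Define $\nu_0=\kappa$ and $\nu_{n+1}=\max(\nu_n^+,\lambda(\nu_n))$, and let $\mu=\sup_n\nu_n$. By Lemma \ref{local}, for some $n$ there is an $\eta$-complete $\nu_n$-normal fine ultrafilter on $P_\kappa(\mu)$. Since $\lambda(\nu_n)<\mu$, it projects to one on $P_\kappa(\lambda(\nu_n))$. This contradiction proves Theorem \ref{gen}.
\end{proof}

We turn to the Main Theorem \ref{main}.

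\medskip
\begin{proof}
The reflection we need is well known (see \cite{BM}), and we include the short argument.

\begin{lemma}\label{refl}
If $\delta$ is $\omega_1$-strongly compact, then $\Refl(\theta)$ holds for every regular $\theta\ge\delta$.
\end{lemma}

\begin{proof}
Let $j:V\to M$ be the ultrapower by a countably complete fine ultrafilter on $P_\delta(\theta)$, and let $\sigma=\sup j''\theta$. Then $\omega<\cf^M(\sigma)<j(\delta)\le j(\theta)$, so $\sigma<j(\theta)$. Let $\la T_n:n<\omega\ra$ be as in the definition of $\Refl(\theta)$. By Lemma \ref{stat}, each $j(T_n)\cap\sigma$ is stationary in $\sigma$. So in $M$, the ordinal $\sigma$ is a common reflection point for $j(\la T_n:n<\omega\ra)$, and elementarity finishes the proof.
\end{proof}

Let $\delta<\kappa$ be strongly compact. By Lemma \ref{refl}, Theorem \ref{gen} applies with $\eta=\kappa$. It gives a $\nu\ge\kappa$, below every $\Sigma_2$-correct cardinal above $\kappa$, such that $\kappa$ is supercompact modulo $\nu$.

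It remains to construct $i$ and $k$. Let $\cf(\lambda)>\nu$. Take $j:V\to M$ with critical point $\kappa$ and a cover $A$ of $V_\lambda$ of width at most $\nu$ with $|A|^M<j(\kappa)$. Expand $(V_\lambda,\in)$ by a well-ordering to a structure $\cal A$, and let $H\in M$ be the Skolem hull of $A$ in $j({\cal A})$. Then $|H|^M<j(\kappa)$. Any finitely many elements of $A$ lie in a single $j(Y)$ with $|Y|\le\nu$, and the Skolem hull of $Y$ in $\cal A$ has size at most $\nu$. So $H$ is also a cover of $V_\lambda$ of width at most $\nu$.

Let $X$ be the class of all $j(f)(a)$, where $f$ is a function in $V$ and $a\in H\cap j(\dom(f))$. Since $H$ is closed under pairing, the usual argument shows that $j''V\subseteq X\prec M$. Let $k:N\to M$ be the inverse of the transitive collapse of $X$, and let $i=k^{-1}\circ j$. Clause (1) is immediate.

Given $a\in H$, choose $h:\nu\to V_\lambda$ with $a$ in the range of $j(h)$. As $\cf(\lambda)>\nu$, we have $h\in V_\lambda$, and so $j(h)\in H$. The least $b$ with $j(h)(b)=a$ therefore belongs to $H$. Composing with $h$, we see that every $x\in X$ is of the form $j(g)(b)$ with $g:\nu\to V$ and $b\in H\cap j(\nu)$. This gives clause (2).

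If in addition $x\in j(V_\lambda)$, we may assume that $g$ takes its values in $V_\lambda$. Then $g\in V_\lambda$, so $j(g)\in H$, and hence $x\in H$. It follows that
\[k''i(V_\lambda)=X\cap j(V_\lambda)=H,\]
which gives clause (3). This completes the proof of the Main Theorem.
\end{proof}

Next we prove the Generalized Main Corollary \ref{gencor}.

\medskip
\begin{proof}
Choose an $\omega_1$-strongly compact $\delta<\mu$. Let $\eta=\max(\delta,\cf(\mu))^+$, and choose an $\eta$-strongly compact $\kappa<\mu$. By Lemma \ref{refl}, Theorem \ref{gen} applies to $\delta$, $\eta$ and $\kappa$. Because $\mu$ is $\Sigma_2$-correct, the cardinal $\nu$ it provides is less than $\mu$. The ultrapowers by the resulting $\nu$-normal ultrafilters witness hypothesis (b) of Proposition \ref{p2}, and hypothesis (a) is assumed. So that proposition gives the conclusion.
\end{proof}

Finally, we prove the Main Corollary \ref{cor}.

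\medskip
\begin{proof}
The first assertion is a special case of Corollary \ref{gencor}. For the second, the $\Sigma_2$-correct limits of strongly compact cardinals form a closed unbounded class, and such a class has arbitrarily large members of cofinality $\omega$.

For the third, let $\la\kappa_\xi:\xi<\omega^2\ra$ be an increasing sequence of strongly compact cardinals, with supremum $\mu$. Apply Lemmas \ref{refl} and \ref{local} with $\delta=\kappa_0$ and $\eta=\kappa=\kappa_1$. They give a $\nu<\mu$ such that $P_\kappa(\lambda)$ carries a $\kappa$-complete $\nu$-normal fine ultrafilter whenever $\kappa\le\lambda<\mu$. Choose $m\ge1$ so that $\mu'=\sup_{\xi<\omega\cdot m}\kappa_\xi$ exceeds $\nu$, and let $\Omega=\kappa_{\omega\cdot m}$. Then $\Omega$ is an inaccessible cardinal between $\mu'$ and $\mu$. In $V_\Omega$, the cardinal $\kappa$ is supercompact modulo $\nu$, and $\mu'$ is a limit of strongly compact cardinals of cofinality $\omega$. Proposition \ref{p2}, applied in $V_\Omega$, shows that $\ITP((\mu')^+)$ holds there.
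\end{proof}

We close by noting that the error in the Main Theorem cannot be removed. Let $\kappa$ be the least measurable limit of supercompact cardinals. Menas's argument shows that $\kappa$ is not supercompact, so no $\nu<\kappa$ will do. On the other hand, $\nu=\kappa$ suffices. For each $\alpha<\kappa$, choose a normal fine measure $U_\alpha$ on $P_{\delta_\alpha}(\lambda)$, where $\delta_\alpha$ is the least supercompact cardinal above $\alpha$, and integrate these with respect to a measure on $\kappa$. A choice function is constant modulo each $U_\alpha$, so it takes at most $\kappa$ values on a set of measure one.

Two questions remain besides equiconsistency. We do not know whether the least strongly compact cardinal must be supercompact modulo some $\nu$. By Theorem \ref{gen}, a counterexample $\kappa$ requires $\Refl(\theta)$ to fail for unboundedly many regular $\theta<\kappa$. We also do not know whether $\ITP(\mu^+)$ holds for every singular limit $\mu$ of strongly compact cardinals, without the assumption of $\Sigma_2$-correctness.

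\end{document}
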